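\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\hh}{\mathbf h}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\KL}{KL}

\title{A real analogue of the Paley graph conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove power decay for the integral of $e^{i\Theta(x,y)/h}$ against a product of two arbitrary Frostman measures on $\R$, of any positive dimension. The phase must satisfy a higher order version of the nonlinearity condition of Cohen--Dyatlov. The phase $\log(x+y)$ does, and this case is a real analogue of the Paley graph conjecture. The main step is a flattening theorem for the moment curve in high dimensions, which we deduce from the planar Furstenberg estimate of Ren--Wang.
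\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the bilinear oscillatory integral
\begin{equation}\label{e:I}
\mathcal I_h(f_1,f_2):=\iint e^{\frac ih\Theta(x,y)}f_1(x)f_2(y)\,d\mu(x)\,d\nu(y).
\end{equation}
Here $\Theta\in C^\infty([0,1]^2;\R)$, the parameter $h>0$ is small, and $\mu,\nu$ are Borel probability measures on $[0,1]$. The model case is that of \emph{$s$-Frostman} measures, which give mass at most $C|I|^s$ to each interval $I$.

If $\partial_x\partial_y\Theta\neq0$, then the standard $L^2$ bound for oscillatory integral operators gives $\mathcal I_h(1,1)=\mathcal O(h^{s-\frac12})$. This is useful only for $s>\frac12$. For $\Theta=xy$ the threshold cannot be lowered, as one sees by placing $\mu,\nu$ on arithmetic progressions. We ask whether some phase gives decay for \emph{every} $s>0$.

For $\Theta=\log(2+x+y)$, the integral tests a sumset against the multiplicative character $z\mapsto z^{i/h}$. The corresponding question in $\mathbb F_p$ is the Paley graph conjecture. It predicts a power saving in $\sum_{a\in A,\,b\in B}\chi(a+b)$ for nontrivial $\chi$ and all sets of size at least $p^s$. It too is classical for $s>\frac12$, and it is open for $s<\frac12$; see~\cite{CYY}. We settle the real question for all $s>0$.

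\subsection{Higher nonlinearity condition and statement of the result}

For $m\geq1$ put
$$
\Delta_m(\Theta):=\det\big(\partial_x^i\partial_y^j\Theta\big)_{1\leq i,j\leq m}.
$$
Then $\Delta_1=\partial_x\partial_y\Theta$, and $\Delta_2=\Delta_1^2\,\partial_x\partial_y\log|\Delta_1|$ where $\Delta_1\neq 0$. So the two hypotheses on the phase in the nonlinear uncertainty principle of Cohen--Dyatlov~\cite{CD} say that $\Delta_1,\Delta_2$ do not vanish. We assume instead, for one large $m$, that
\begin{equation}\label{e:nonlin}
\Delta_m(\Theta)\neq0\quad\text{on }[0,1]^2.
\end{equation}
For $\log(2+x+y)$, and for $(2+x+y)^c$ with $c\notin\{0,1,2,\dots\}$, this holds for all $m$; see~\S\ref{s:examples}. Our assumption on a measure is
\begin{equation}\label{e:frost}
\mu(I)\leq h^{-\epsilon}|I|^s\quad\text{for all intervals $I$ with }|I|\geq h^\tau.
\end{equation}

\begin{theorem}\label{t:main}
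For all $s,\tau\in(0,1]$ there is $m_0$ such that for every $m\geq m_0$ there is $\epsilon>0$ with the following property. If $\Theta$ satisfies~\eqref{e:nonlin}, $h\in(0,1]$, and both $\mu$ and $\nu$ satisfy~\eqref{e:frost}, then
\begin{equation}\label{e:main}
|\mathcal I_h(f_1,f_2)|\leq Ch^\epsilon\|f_1\|_{L^2(\mu)}\|f_2\|_{L^2(\nu)}.
\end{equation}
The constant $C$ depends only on $s,\tau,m,\Theta$.
\end{theorem}

Some comments on the statement:
\begin{itemize}
\item No regularity or self-similarity is assumed. Since $\tau$ can be small, the measures may be arbitrary at most scales between $h$ and $1$.
\item Some nonconcentration is necessary. For measures supported on intervals of length $h^{\frac12}$, the oscillation can be absorbed into $f_1,f_2$.
\item The order $m$ has to grow as $s\to0$; see~\S\ref{s:examples}.
\item The exponent $\epsilon$ is not explicit. The proof uses many scales and says nothing about $\mathbb F_p$.
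\end{itemize}

\begin{corollary}\label{c:main}
Let $s,\tau\in(0,1]$ and $R\geq1$. There is $\epsilon>0$ such that:
\begin{enumerate}
\item If $A,B\subset(0,\infty)$ are Borel sets of Hausdorff dimension greater than $s$, then $\log(A+B)$ has Fourier dimension at least $\epsilon$. The $k$-fold product set $(A+B)\cdots(A+B)$ has nonempty interior when $k>1/\epsilon$.
\item Let $A,B\subset[N,2N]$ be finite. Assume that $\#(A\cap I)\leq N^\epsilon(|I|/N)^s\#A$ for all intervals with $|I|\geq N^{1-\tau}$, and likewise for $B$. Then
$$
\Big|\sum_{a\in A,\,b\in B}(a+b)^{it}\Big|\leq CN^{-\epsilon}\,\#A\,\#B\quad\text{for }N^{1/R}\leq|t|\leq N^R.
$$
\item Let $\Theta$ satisfy~\eqref{e:nonlin} for all $m$. Let $X,Y\subset[0,1]$ be sets whose normalized Lebesgue measures satisfy~\eqref{e:frost}. Then the operator $L^2(Y)\to L^2(X)$ with kernel $h^{-\frac12}e^{\frac ih\Theta}$ has norm at most $Ch^{-\frac12+\epsilon}\sqrt{|X|\,|Y|}$.
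\end{enumerate}
\end{corollary}

\subsection{Flattening on the moment curve}

Let $\gamma(x):=(x,x^2,\dots,x^d)$. In~\S\ref{s:reduction} we reduce Theorem~\ref{t:main} to the following result. It says that for large $d$, high convolution powers of $\gamma_*\mu$ have almost full dimension.

\begin{theorem}\label{t:flat}
For all $s,\tau,\eta\in(0,1]$ there is $d_0$ such that for every $d\geq d_0$ there are $\epsilon,h_0>0$ and $K\in\mathbb N$ with the following property. If $h\leq h_0$ and $\mu$ satisfies~\eqref{e:frost}, then
$$
(\gamma_*\mu)^{*K}(Q)\leq h^{(1-\eta)d}\quad\text{for every cube $Q\subset\R^d$ of side }h.
$$
\end{theorem}

For almost regular measures the method gives the optimal exponent in every dimension.

\begin{theorem}\label{t:sharp}
For all $d\geq1$ and $s,\eta\in(0,1]$ there are $\epsilon,h_0>0$ and $K\in\mathbb N$ with the following property. Let $h\leq h_0$ and let $\mu$ satisfy~\eqref{e:frost} with $\tau=1$. Assume that for each $r\in[h,1]$ the support of $\mu$ is covered by at most $h^{-\epsilon}r^{-s}$ intervals of length $r$. Then for every cube $Q$ of side $h$,
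$$
(\gamma_*\mu)^{*K}(Q)\leq h^{D_d(s)-\eta},\qquad D_d(s):=\sum_{j=1}^d\min(js,1).
$$
\end{theorem}

The exponent $D_d(s)$ cannot be increased; see~\S\ref{s:examples}. We do not know whether the covering assumption can be dropped when $d\geq3$.

\subsection{Earlier work and sources of the ideas}

Decay for measures of small dimension has been known in the presence of extra structure. Bourgain~\cite{B10} treated the phase $x_1\cdots x_k$ in many independent variables, and Orponen--de Saxc\'e--Shmerkin~\cite{OSS} found the sharp condition on the dimensions. Nonlinear images of self-similar measures are studied in~\cite{BY} and the papers cited there. We know of no earlier result for two arbitrary Frostman measures in which $s$ can be arbitrarily small. In the discrete setting, Li~\cite{Li} and Lewko~\cite{Lewko} recently constructed special functions with exponentially small discrepancy on all product sets of any fixed entropy rate.

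Part~(3) of Corollary~\ref{c:main} is a fractal uncertainty principle. For $s$-regular sets, Dyatlov--Jin~\cite{DJ} improved the volume bound by a power that depends on the regularity constant. Bourgain--Dyatlov~\cite{BD} obtained a power depending only on $s$ for limit sets of Schottky groups. The results of Cohen--Dyatlov~\cite{CD,CD2} need no group structure and concern the critical dimension $\frac12$.

The closest result to Theorems~\ref{t:flat} and~\ref{t:sharp} is due to Orponen--Puliatti--Py\"or\"al\"a~\cite{OPP}. They obtain the sharp exponent $D_2(s)$ for all Frostman measures on the parabola. By H\"older's inequality this gives decay for $\Theta=xy+x^2y^2$ when $s>\frac13$. Flattening is also known for uniformly perfect measures on planar curves~\cite{AO}, and for self-similar measures on curves in $\R^d$~\cite{AK}.

Our starting point is the key idea of~\cite{CD}. Taking moments turns the oscillatory integral into an additive energy. Nonlinearity makes a family of projections rotate as the base point moves, and a projection theorem then rules out large energy. In~\cite{CD} this is done once, at scale $h^{\frac12}$. We do it for each pair of consecutive Taylor coefficients and at almost every scale. Section~\ref{s:sub} shows how to add up the resulting gains.

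Several other ingredients are borrowed. The use of H\"older's inequality in~\S\ref{s:reduction} is Vinogradov's. Waiting for $L^2$ norms of convolution powers to stabilize is due to Bourgain--Gamburd~\cite{BG}, and~\cite{OPP} combines this with the Furstenberg estimate~\cite{RW}. Lipschitz branching functions come from Keleti--Shmerkin~\cite{KS}, and submodularity for anisotropic boxes plays a central role in the work of B\'enard--He~\cite{BH}. The gap filling in~\S\ref{s:fill} is modelled on Schnirelmann's density inequality.

\section{Submodular functions}\label{s:sub}

This section contains no measures on curves. Its main result, Proposition~\ref{p:fill}, will be applied to the entropy of a random vector, viewed as a function of the resolutions in the $d$ coordinates.

\subsection{Profiles}

We write $\vee,\wedge$ for the coordinatewise maximum and minimum in $\R^d$, and $\one:=(1,\dots,1)$. A \emph{profile} is a function $\Phi:\R^d\to\R$ such that for all $\alpha,\beta\in\R^d$, $r\geq0$, and $j$,
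$$
0\leq\Phi(\alpha+re_j)-\Phi(\alpha)\leq r,\qquad
\Phi(\alpha\vee\beta)+\Phi(\alpha\wedge\beta)\leq\Phi(\alpha)+\Phi(\beta).
$$
If $\Phi$ is a profile, so are $\Phi(\cdot\vee\beta)$ and $\Phi(\cdot\wedge\beta)$. Suppose that $\alpha\leq\alpha'$, $w\geq0$, and $\alpha_j=\alpha_j'$ whenever $w_j>0$. The second inequality, applied to $\alpha+w$ and $\alpha'$, gives
\begin{equation}\label{e:dim}
\Phi(\alpha'+w)-\Phi(\alpha')\leq\Phi(\alpha+w)-\Phi(\alpha).
\end{equation}
We will need the derivatives of $\Phi$ on the plane of arithmetic progressions
$$
\lambda(t,a):=(t+a,\,t+2a,\,\dots,\,t+da).
$$
For $d\geq3$ this plane is a null set, so Rademacher's theorem does not apply.

\begin{lemma}\label{l:diff}
A profile is differentiable at $\lambda(t,a)$ for almost every $(t,a)\in\R^2$.
\end{lemma}

\begin{proof}
Fix a nonnegative $\chi\in C_c^\infty(\R^2)$ and put $\|u\|:=\int|u|\chi\,dt\,da$. Constants depend only on $\chi$ and $d$.

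\smallskip\noindent 1. Assume first that $\Phi$ is smooth. Then $\partial_i\partial_j\Phi\leq0$ for $i\neq j$. Hence for each fixed $z\in\R^d$,
$$
\sum_i i\,(\partial_a-i\partial_t)\big[\partial_i\Phi(\lambda+z)\big]
=\sum_{i,j}i(j-i)\,\partial_i\partial_j\Phi(\lambda+z)
=\sum_{i<j}(j-i)^2\,|\partial_i\partial_j\Phi(\lambda+z)|.
$$
Integrate against $\chi$, integrate by parts, and use $|\partial_i\Phi|\leq1$. This gives $\|\partial_i\partial_j\Phi(\lambda+z)\|\leq C$ for $i\neq j$, uniformly in $z$. The $i$-th coordinate of $z-z_i\one$ vanishes, so
$$
\|\partial_i\Phi(\lambda+z)-\partial_i\Phi(\lambda+z_i\one)\|\leq C|z|.
$$
Put $\phi_i:=(\partial_i\Phi)\circ\lambda$ and integrate along the segment from $0$ to $z$. We get
\begin{equation}\label{e:rem}
\|R(\cdot,z)\|\leq C|z|^2,\qquad
R(t,a,z):=\Phi(\lambda+z)-\Phi(\lambda)-\sum_i\int_0^{z_i}\phi_i(t+r,a)\,dr.
\end{equation}

\noindent 2. The mollifications of a general profile are smooth profiles. Let $\phi_i:\R^2\to[0,1]$ be Borel weak-$*$ limit points of the corresponding functions. Then~\eqref{e:rem} holds for $\Phi$, by weak lower semicontinuity of the norm.

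Thus $\sum_n2^n\|R(\cdot,2^{-n}z)\|<\infty$. For almost every $(t,a)$ with $\chi(t,a)>0$, it follows that $R(t,a,2^{-n}z)=o(2^{-n})$ for all rational $z$. As $R$ is Lipschitz in $z$, this implies $R(t,a,z)=o(|z|)$. By Lebesgue's differentiation theorem in $t$, the integrals in~\eqref{e:rem} equal $\phi_i(t,a)z_i+o(|z|)$ for almost every $(t,a)$.
\end{proof}

\subsection{Filling up a profile}\label{s:fill}

Put $b_j(t,a):=\partial_j\Phi(\lambda(t,a))\in[0,1]$. Let $g:[0,1]\to\R$ be nondecreasing and 1-Lipschitz, with $g(0)=0$. We call $(\Phi,g)$ a \emph{compatible pair} if for almost every $(t,a)\in(0,1)^2$ and all $1\leq k<d$,
\begin{align}
\label{e:input}
t+a<1&\ \Longrightarrow\ b_1(t,a)\geq g'(t+a),\\
\label{e:chain}
t+(k+1)a<1,\ \ g'(a)>0,\ \ b_k(t,a)>0&\ \Longrightarrow\ b_{k+1}(t,a)\geq\min\big(1,\,b_k(t,a)+g'(a)\big).
\end{align}

\begin{proposition}\label{p:fill}
For all $s,\tau,\eta\in(0,1]$ there is $d_0$ with the following property. If $d\geq d_0$, $(\Phi,g)$ is a compatible pair, and $g(a)\geq sa$ on $[0,\tau]$, then $\Phi(\one)-\Phi(0)\geq(1-\eta)d$.
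\end{proposition}

If $g'\geq s$ almost everywhere, this follows at once by iterating~\eqref{e:chain}. The difficulty is that $g'$ may vanish on most of $[0,1]$. It helps to regard $a$ as time and $b_j$ as the density of particles that move to the left with speed $j$. At times when $g'(a)>0$, a slow particle forces a full flux of fast particles past it. These must have started to its right. They serve as the slow particles in the next round.

\subsubsection{Choosing the initial time}

Fix $\sigma\leq s/4$ with $1/\sigma\in\mathbb N$. Put $\zeta:=\min(\eta/4,\tau/2)$, $U:=1-\zeta$, and $S_0:=\{g'\geq s/2\}$. Since $g'\leq1$, we have $|S_0\cap[0,a]|\geq2\sigma a$ for $a\leq\tau$. Consider the Lipschitz functions
$$
\varphi(a):=|S_0\cap[0,a]|-\sigma a,\qquad \varphi_*(a):=\min_{[a,\tau]}\varphi.
$$
The function $\varphi_*$ is nondecreasing, $\varphi_*(0)=0$, and $\varphi_*(a)\geq\sigma a$. So $\varphi_*'>0$ on a set of positive measure in every neighborhood of $0$. At almost every such point we have $\varphi_*=\varphi$ and $\varphi'=\varphi_*'$, so the point lies in $S_0$.

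Choose such a point $a_*\leq\zeta/d$. By Fubini's theorem we can require that, for almost every $t$, the profile $\Phi$ is differentiable at $\lambda(t,a_*)$ and~\eqref{e:chain} holds at $(t,a_*)$.

Now replace $\Phi$ by $\Phi(\cdot+\lambda(0,a_*))$, redefine $b_j$ accordingly, and put $S:=S_0-a_*$. It suffices to prove $\Phi(U\one)-\Phi(0)\geq(1-\eta)d$ for the new profile. We have:
\begin{enumerate}
\item[(a)] $|S\cap[0,a]|\geq\sigma a$ for $0\leq a\leq\tau/2$.
\item[(b)] $b_1(t,a)>0$ for almost every $(t,a)\in(0,\infty)^2$ with $t+a\in S$ and $t+a<U$.
\item[(c)] If $b_j(t,a)>0$, $j+1/\sigma\leq k\leq d$, and $t+ka<U$, then $b_k(t,a)=1$. This holds for almost every $(t,a)\in(0,\infty)^2$ with $a\in S$. It also holds for $a=0$ and almost every $t>0$.
\end{enumerate}

\subsubsection{Tracers}

\begin{definition}
Let $J\in\mathbb N$ and $A>0$. A \emph{$(J,A)$-tracer} is a Lipschitz function $G$ on $\R\times[0,A]$ such that almost everywhere
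\begin{itemize}
\item $0\leq\partial_aG\leq J\partial_tG$, and
\item if $\partial_tG(t,a)>0$, then $t>0$ and $b_j(t,a)>0$ for some $j\leq J$.
\end{itemize}
It \emph{marks} $t_0$ if $G(\cdot,0)$ is nonconstant on every neighborhood of $t_0$. An interval $[t_0,t_0+l]\subset[0,U]$ with $l>0$ is \emph{$J$-admissible} if some $(J,l/J)$-tracer marks $t_0$.
\end{definition}

A tracer is nondecreasing in $t$ and satisfies
\begin{equation}\label{e:speed}
G(t,0)\leq G(t,a)\leq G(t+Ja,0).
\end{equation}
Define
$$
\Omega_J:=\{t\in(0,U):b_j(t,0)>0\text{ for some }j\leq J\},\qquad B:=512\sigma^{-3},\qquad c:=\sigma^2/128.
$$

\begin{lemma}\label{l:step}
Let $I$ be $J$-admissible, where $J\geq\max(1/\sigma,2/\tau)$ and $BJ\leq d$. Then:
\begin{enumerate}
\item[(i)] $|\Omega_{BJ}\cap I|\geq c|I|$.
\item[(ii)] There is a closed set $\mathcal K\subset I$, containing the left endpoint of $I$, with $|\mathcal K|\geq c|I|$. Every closed subinterval of $I$ of positive length with left endpoint in $\mathcal K$ is $BJ$-admissible.
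\end{enumerate}
\end{lemma}

\begin{proof}
Write $I=[t_0,u]$ and $l:=u-t_0$. Put
$$
N:=\frac{64J}{\sigma^2},\quad a_1:=\frac lN,\quad a_0:=\frac{\sigma a_1}4,\quad
\beta:=\lambda(t_0,a_0),\quad \beta':=\beta\vee u\one.
$$
In Steps 1--3 we prove that
\begin{equation}\label{e:flux}
\Phi(\beta')-\Phi(\beta)\geq\sigma Nl/16.
\end{equation}

\noindent 1. Let $G$ be a $(J,l/J)$-tracer marking $t_0$, and let $0<\kappa<a_0$. Take a smooth nondecreasing function $\psi$ that equals $0$ up to $G(t_0-\kappa,0)$ and equals $1$ from $G(t_0+\kappa,0)$ on. Then $\widetilde G:=\psi\circ G$ is again a tracer. By~\eqref{e:speed}, $\partial_t\widetilde G(\cdot,a)$ is a probability density supported in
\begin{equation}\label{e:strip}
t_0-Ja-\kappa\leq t\leq t_0+\kappa.
\end{equation}
Put $F(t,a):=\Phi(\lambda(t,a)\wedge\beta')$ and $\mathcal Q(a):=\int F\,\partial_t\widetilde G\,dt$. Then
\begin{equation}\label{e:jac}
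\mathcal Q(a_1)-\mathcal Q(2a_0)=\int_{2a_0}^{a_1}\!\int\big(\partial_aF\,\partial_t\widetilde G-\partial_tF\,\partial_a\widetilde G\big)\,dt\,da.
\end{equation}
To see this, mollify $\widetilde G$ in $t$, differentiate under the integral, integrate by parts in $t$, and pass to the limit.

\smallskip\noindent 2. Let $2a_0\leq a\leq a_1$ and let $t$ satisfy~\eqref{e:strip}. If $j>3N/\sigma$, then
$$
t+ja-t_0>(j-J-1)a\geq\tfrac43ja_0>\max(ja_0,l).
$$
So the $j$-th coordinate of $\lambda\wedge\beta'$ is locally constant. It follows that $0\leq\partial_tF\leq3N/\sigma$.

If $k<N$, then $t+ka<u$. By monotonicity and~\eqref{e:dim}, we get $\partial_aF\geq\sum_{k<N}kb_k$ almost everywhere. If moreover $a\in S$ and $\partial_t\widetilde G>0$, then (c) gives $b_k=1$ for $2J\leq k<N$. In that case $\partial_aF\geq N^2/4$.

The integrand in~\eqref{e:jac} is therefore at least
$$
\Big(\frac{N^2}4\,1_S(a)-\frac{3NJ}\sigma\Big)\partial_t\widetilde G.
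$$
By (a), we have $|S\cap[2a_0,a_1]|\geq\sigma a_1/2$. Hence $\mathcal Q(a_1)-\mathcal Q(2a_0)\geq\sigma Nl/8-3Jl/\sigma$.

\smallskip\noindent 3. Clearly $\mathcal Q(a_1)\leq\Phi(\beta')$. For $a=2a_0$ and $t$ as in~\eqref{e:strip}, we have $\beta_j-(t+ja)\leq(2J+1-j)a_0$. Thus
$$
\mathcal Q(2a_0)\geq\Phi(\beta)-3J^2a_0\geq\Phi(\beta)-Jl.
$$
Since $4J/\sigma=\sigma N/16$, this proves~\eqref{e:flux}.

\smallskip\noindent 4. Note that $a_0/2=l/(BJ)$. On $\R\times[0,a_0/2]$ define
$$
G^+(t,a):=\min\{\Phi(\lambda(t,a)\vee\beta),\,\Phi(\beta')\}.
$$
This function equals $\Phi(\beta)$ for $t\leq t_0$ and $\Phi(\beta')$ for $t\geq u$. For $t_0<t<u$, let $\tilde b_j$ be the partial derivatives of $\Phi(\cdot\vee\beta)$ at $\lambda(t,a)$. They exist almost everywhere by Lemma~\ref{l:diff}, and $\tilde b_j\leq b_j$ by~\eqref{e:dim}. For $j>BJ$ we have $t+ja<\beta_j$, so $\tilde b_j=0$. Almost everywhere, the gradient of $G^+$ is either zero or $(\sum\tilde b_j,\sum j\tilde b_j)$. Thus $G^+$ is a $(BJ,l/(BJ))$-tracer.

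For almost every $t\in I$, the inequality~\eqref{e:dim} also gives
$$
\partial_tG^+(t,0)\leq\sum_{j\leq BJ}b_j(t,0)\leq BJ\cdot1_{\Omega_{BJ}}(t).
$$
So the set $P:=\{t\in I:\partial_tG^+(t,0)>0\}$ lies in $\Omega_{BJ}$, up to a null set. By~\eqref{e:flux}, $|P|\geq\sigma Nl/(16BJ)=cl$. This proves (i).

The tracer $G^+$ marks every point of $\overline P$, and $G$ marks $t_0$. A tracer remains one when $J$ is increased or $A$ is decreased. So (ii) holds with $\mathcal K:=\overline P\cup\{t_0\}$.
\end{proof}

\subsubsection{Filling the gaps}

\begin{proof}[Proof of Proposition~\ref{p:fill}]
1. Let $I$ be $J$-admissible, with $J\geq\max(1/\sigma,2/\tau)$ and $B^{n+1}J\leq d$. We claim that
\begin{equation}\label{e:gaps}
|I\setminus\Omega_{B^{n+1}J}|\leq(1-c)^n|I|.
\end{equation}
This is trivial for $n=0$. Let $n\geq1$ and take $\mathcal K$ from Lemma~\ref{l:step}. Apply part (i) to short intervals with left endpoint in $\mathcal K$. It shows that $\Omega_{B^2J}$ has positive lower density at every point of $\mathcal K$, except perhaps the right endpoint of $I$. By Lebesgue's density theorem, almost all of $\mathcal K$ lies in $\Omega_{B^2J}$.

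The closures of the components of $I\setminus\mathcal K$ are $BJ$-admissible, and their total length is at most $(1-c)|I|$. Applying the case $n-1$ to each of them gives~\eqref{e:gaps}.

\smallskip\noindent 2. Put $A:=\sigma\zeta/2$. By (b), the function
$$
G(t,a):=\big|S\cap[A,\zeta]\cap(-\infty,t+a]\big|
$$
is a $(1,A)$-tracer. By (a), it marks some $t_0\in[A,\zeta]$. So $[t_0,U]$ is $J$-admissible for $J:=\lceil1/A\rceil$.

Choose $n$ with $(1-c)^n\leq\eta/4$, and put $J':=B^{n+1}J$ and $d_0:=\lceil8J'/\eta\rceil$. These numbers depend only on $s,\tau,\eta$. For $d\geq d_0$, the bound~\eqref{e:gaps} gives $|\Omega_{J'}|\geq1-3\eta/4$. By (c) with $a=0$,
$$
\Phi(U\one)-\Phi(0)=\int_0^U\sum_kb_k(t,0)\,dt\geq(d-2J')\,|\Omega_{J'}|\geq(1-\eta)d.\qedhere
$$
\end{proof}

\section{Decay for nonlinear phases}

\subsection{Basic properties}

\subsubsection{Examples}\label{s:examples}

\begin{enumerate}
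\item Let $\Theta=\phi(x+y)$, where $\phi''(z)$ is a nonzero multiple of $z^{-p}$ and $z>0$. Write $(p)_n:=p(p+1)\cdots(p+n-1)$. Then $\Delta_m$ is a nonvanishing multiple of
$$
\det\big((p)_{i+j}\big)_{0\leq i,j<m}=\prod_{j<m}j!\,(p)_j.
$$
This identity follows from $(p)_{i+j}=(p)_i(p+i)_j$ and the Vandermonde formula. So $\Delta_m\neq0$ for all $m$ if $\phi=\log$, or if $\phi(z)=z^c$ with $c\notin\{0,1,2,\dots\}$. Affine changes of $x$ and of $y$ preserve this property.

\item For $\Theta=(x+y)^{m+1}$, the determinant $\Delta_m$ is a nonzero constant. Let $\mu=\nu$ be uniform on $M^{-1}\{1,\dots,M\}$ and put $h:=(2\pi M^{m+1})^{-1}$. Then $\mu(I)\leq C|I|^{1/(m+1)}$ for $|I|\geq h$, but $\mathcal I_h(1,1)=1$. So for $\tau=1$, Theorem~\ref{t:main} requires $m+1>1/s$.

\item Fix $n>1/\epsilon$, let $M$ be a large integer, and put $h:=M^{-n}$. The uniform measure on $\{\sum_{i=1}^nk_iM^{-i}:k_i\in\mathbb Z\cap[0,M^s)\}$ satisfies the assumptions of Theorem~\ref{t:sharp}. A sum of $K$ numbers $x^j$, with $x$ in this set, has the form $\sum_{i\leq jn}c_iM^{-i}$ with integers $0\leq c_i\leq Kn^jM^{js}$. For $js<1$, these sums meet $\mathcal O(h^{-js})$ dyadic intervals of length comparable to $h$. Hence some cube of side $h$ has mass $\gtrsim h^{D_d(s)}$.
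\end{enumerate}

\subsubsection{Proof of Corollary~\ref{c:main}}

For (1), Frostman's lemma gives $s$-Frostman measures on compact subsets of $A$ and $B$. Rescale them to $[0,1]$ and apply Theorem~\ref{t:main} and Example~(1), with $h=1/|\xi|$. The image of the product measure under $\log(x+y)$ then has Fourier transform $\mathcal O(|\xi|^{-\epsilon})$. When $k\epsilon>1$, its $k$-fold convolution has a continuous density.

For (2), rescale $[N,2N]$ to $[0,1]$ and use the normalized counting measures. Apply Theorem~\ref{t:main} with $h=1/|t|$ and with $\tau/R$ in place of $\tau$, and then divide $\epsilon$ by $R$. Part~(3) is~\eqref{e:main} for the normalized Lebesgue measures on $X$ and $Y$. \qed

\subsection{Reducing to flattening}\label{s:reduction}

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Theorem~\ref{t:flat}]
Put $\eta:=s/300$. Let $d_0$ be given by Theorem~\ref{t:flat} for the parameters $(s/2,\tau/2,\eta)$, and let $m\geq m_0:=\max(d_0,1/\tau)$. Put $d:=\lceil16m/s\rceil$ and let $K$ be the corresponding integer in Theorem~\ref{t:flat}. We take $\epsilon\leq1/(4d)$ and may assume that $h$ is small.

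It suffices to prove $|\mathcal I_h(f_1,f_2)|\leq Ch^{\epsilon'}$ for $|f_1|,|f_2|\leq1$, with some $\epsilon'=\epsilon'(s,\tau,m)>0$. Indeed, interpolation with the trivial bound on $L^1(\mu)\times L^1(\nu)$ then gives~\eqref{e:main} for $\epsilon\leq\epsilon'/2$.

\smallskip\noindent 1. Let $r_0$ be the largest power of $2$ that is at most $h^{1/d}$. We decompose $\mu$ by a greedy procedure, starting with $\mu':=\mu$. As long as $\mu'$ has mass at least $h^{1/(2d)}$, choose a dyadic interval $I$ that maximizes $\mu'(I)|I|^{-s/2}$ subject to $h^\tau\leq|I|\leq r_0$. Split off $\mu'|_I$ as a piece, and continue with the rest of $\mu'$. This stops after finitely many steps.

The maximum is at least $h^{1/(2d)}r_0$. By~\eqref{e:frost}, it is at most $h^{-\epsilon}|I|^{s/2}$. Hence
\begin{equation}\label{e:len}
h^{1/(4m)}\leq h^{4/(sd)}\leq|I|\leq h^{1/d}.
\end{equation}
In particular $|I|\geq h^{\tau/2}$. Rescale the piece to a probability measure on $[0,1]$. By maximality, it gives mass at most $C|I'|^{s/2}$ to each interval with $|I'|\geq h^{\tau/2}$. So Theorem~\ref{t:flat} applies to it.

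Decompose $\nu$ in the same way. The two remainders contribute at most $2h^{1/(2d)}$. It is thus enough to bound the normalized integral over one pair of pieces.

\smallskip\noindent 2. Let the pieces live on intervals with left endpoints $x_0,y_0$ and lengths $r_1,r_2$. Call their rescalings $\mu_1,\mu_2$. Taylor expand $\Theta(x_0+r_1u,y_0+r_2v)$, and absorb the terms that depend on one variable into $f_1,f_2$. Up to an error $\mathcal O(h^{1/d})$, the integral becomes
$$
\mathcal I':=\iint e^{i\langle\gamma(u),A\gamma(v)\rangle}f_1(u)f_2(v)\,d\mu_1(u)\,d\mu_2(v),\qquad
A_{jk}:=\frac{r_1^jr_2^k}{h\,j!\,k!}\,\partial_x^j\partial_y^k\Theta(x_0,y_0).
$$
Let $A'$ be the upper left $m\times m$ block of $A$. By~\eqref{e:nonlin} and~\eqref{e:len},
\begin{equation}\label{e:A}
\|A\|\leq Ch^{-1+2/d},\qquad
|\det A'|\geq C^{-1}h^{-m}(r_1r_2)^{m(m+1)/2}\geq C^{-1}h^{-m/2}.
\end{equation}

\noindent 3. For $j=1,2$, let $P_j$ be the convolution of $(\gamma_*\mu_j)^{*K}$ with its reflection. Apply H\"older's inequality in $u$ and expand the $2K$-th power. This gives
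$$
|\mathcal I'|^{2K}\leq\int\Big|\int e^{i\langle\gamma(u),Aw\rangle}\,d\mu_1(u)\Big|\,dP_2(w).
$$
Doing the same in $w$, we get
$$
|\mathcal I'|^{4K^2}\leq\iint e^{i\langle z,Aw\rangle}\,dP_1(z)\,dP_2(w).
$$
Convolve $P_1,P_2$ with the uniform probability measure on $[0,h]^d$. By~\eqref{e:A}, this changes the last integral by $\mathcal O(h^{2/d})$. The new measures are supported in a fixed cube. By Theorem~\ref{t:flat}, their densities are at most $h^{-\eta d}$.

Fix the last $d-m$ coordinates of $z$ and of $w$, and apply Plancherel's theorem in the first $m$. Since $d\leq17m/s$, we obtain
$$
|\mathcal I'|^{4K^2}\leq C|\det A'|^{-\frac12}h^{-2\eta d}+Ch^{2/d}\leq Ch^{m/8}+Ch^{2/d}.\qedhere
$$
\end{proof}

\subsection{Flattening via projection theory}

We now prove Theorems~\ref{t:flat} and~\ref{t:sharp}. Logarithms are in base $2$.

\subsubsection{A Furstenberg estimate}

Let $\delta$ be a negative power of $2$. A nonempty family $\mathcal P$ of dyadic $\delta$-cubes is a \emph{$(\delta,q,C)$-set} if each ball of radius $r\in[\delta,1]$ meets at most $Cr^q\,\#\mathcal P$ of them. A \emph{dyadic $\delta$-tube} is the union of the lines $y=\theta x+\omega$, where $(\theta,\omega)$ ranges over a dyadic $\delta$-square in $[-1,1]\times\R$. Its \emph{slope} is the range of $\theta$.

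\begin{theorem}[Ren--Wang {\cite[Theorem~4.1]{RW}}]\label{t:RW}
For all $p\in(0,1]$, $q\in(0,2]$, and $\kappa>0$ there is $\epsilon>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,q,\delta^{-\epsilon})$-set of squares in $[0,1)^2$, and let $\mathcal T$ be a family of dyadic $\delta$-tubes. Assume that each square in $\mathcal P$ meets a subfamily of $\mathcal T$ whose slopes form a $(\delta,p,\delta^{-\epsilon})$-set. Then
$$
\#\mathcal T\geq\delta^{-p-\min(q,\frac{p+q}2,1)+\kappa}.
$$
\end{theorem}

In~\cite{RW} the subfamilies have a common size $M$, up to a constant factor, and $M$ replaces $\delta^{-p}$ in the bound. The version above follows by pigeonholing, since $M\gtrsim\delta^{-p+\epsilon}$.

\subsubsection{From concentration to a profile}

The next proposition turns a sequence of counterexamples into a compatible pair.

\begin{proposition}\label{p:limit}
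Let $D\leq d$ and $K_n:=2dn+1$. Let $h_n=2^{-L_n}$, where $L_n$ is a positive multiple of $n!$, and let $\mu_n$ be probability measures on $[0,1]$. Assume that $(\gamma_*\mu_n)^{*2K_n}$ gives mass at least $h_n^{D+o(1)}$ to some cube of side $h_n$.

Then there is a compatible pair $(\Phi,g)$ with $\Phi(\one)-\Phi(0)\leq D$. Moreover, for rational $a\in[0,1]$,
\begin{equation}\label{e:g}
\liminf_n\frac{-\log\max_I\mu_n(I)}{L_n}\leq g(a)\leq\limsup_n\frac{\log\#\{I:\mu_n(I)>0\}}{L_n},
\end{equation}
where $I$ ranges over the dyadic intervals of length $h_n^a$.
\end{proposition}

The proof occupies the rest of this subsection, up to~\S\ref{s:end}. We drop the index $n$. For rational $a$, the number $h^a$ is a power of $2$ once $n$ is large. We write
$$
[x]_a:=h^a\lfloor h^{-a}x\rfloor,\qquad
[z]_\alpha:=([z_1]_{\alpha_1},\dots,[z_d]_{\alpha_d}).
$$
A scalar subscript on a vector is applied to every coordinate. We use $H$ for Shannon entropy, $I(\cdot\,;\cdot)$ for mutual information, and $\KL$ for relative entropy.

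\smallskip\noindent\emph{A coupling.} Let $\mu'$ be the image of $\mu$ under $x\mapsto[x]_1$. Let $\rho_k$ be the law of a sum of $k$ independent copies of $[\gamma(x)]_1$ with $x\sim\mu'$. The additive energies $E_k:=\sum_z\rho_k(z)^2$ are nonincreasing and at most $1$.

The cube in the hypothesis has mass at most $(CK)^d\max\rho_{2K}\leq(CK)^dE_K$. Hence $E_K\geq h^{D+o(1)}\geq h^{2d}$. So there is $k<K$ with $E_k\leq h^{-1/n}E_{k+1}$. Define random variables $X,Y$ and $Z:=Y+[\gamma(X)]_1$ by
$$
\mathbb P(X=x,\,Y=y):=\frac{\mu'(x)\,\rho_k(y)\,\rho_{k+1}(y+[\gamma(x)]_1)}{E_{k+1}}.
$$
Put $\tilde\rho_k:=\rho_k^2/E_k$. Then $Z$ has law $\tilde\rho_{k+1}$, and
\begin{equation}\label{e:KL}
\begin{aligned}
&\KL(\mathbb P_{X,Y}\,\|\,\mu'\times\tilde\rho_k)+\KL(\mathbb P_{X,Z}\,\|\,\mu'\times\tilde\rho_{k+1})\\
&\qquad=\mathbb E\log\frac{\rho_{k+1}(Z)E_k}{\rho_k(Y)E_{k+1}}+\mathbb E\log\frac{\rho_k(Y)}{\rho_{k+1}(Z)}
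=\log\frac{E_k}{E_{k+1}}\leq\frac Ln.
\end{aligned}
\end{equation}
With probability at least $1-h^{1/n}$, the variable $Z$ lies in the set $\{\rho_{k+1}\geq h^{1/n}E_{k+1}\}$. This set has at most $h^{-D-o(1)}$ elements.

\smallskip\noindent\emph{Rates.} Let $\xi$ be a function of $(X,Y)$. It takes at most $h^{-d-2}$ values. Let $\iota(\xi)$ be $-L^{-1}\log$ of the probability of its observed value, so that $\mathbb P(\iota(\xi)>d+2+r)\leq h^r$. We say that $\xi$ has \emph{rate} $\hh(\xi)$ if $\iota(\xi)\to\hh(\xi)$ in probability. In that case $H(\xi)/L\to\hh(\xi)$. So rates, and the conditional rates $\hh(\xi\mid\xi'):=\hh(\xi,\xi')-\hh(\xi')$, obey the Shannon inequalities.

\begin{lemma}\label{l:rates}
Let $\xi_1,\xi_2,\dots$ be functions of $(X,Y)$. After passing to a subsequence and conditioning on events of probability at least $n^{-1/2}$, every $\xi_i$ has a rate.
\end{lemma}

\begin{proof}
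Fix $M$. By pigeonholing, for large $n$ there is an event of probability at least $c_M>0$ on which each of $\iota(\xi_1),\dots,\iota(\xi_M)$ lies in an interval of length $1/M$ inside $[0,d+3]$. Let $M\to\infty$ so slowly that $c_M\geq n^{-1/2}$. Pass to a subsequence along which these intervals converge.

The conditioned law $\mathbb P'$ satisfies $\mathbb P'\leq\sqrt n\,\mathbb P$. The values $v$ with $\mathbb P'(\xi_i=v)<\mathbb P(\xi_i=v)/n$ have total $\mathbb P'$-probability at most $1/n$. So with probability $1-o(1)$, conditioning changes $\iota(\xi_i)$ by at most $L^{-1}\log n=o(1)$.
\end{proof}

We apply the lemma to all finite tuples of the variables that appear below, for all rational values of their parameters. This is a countable family. From now on we work with the conditioned law.

For any probability measure $\mathbb Q$, we have
$$
\KL(\mathbb P'\,\|\,\mathbb Q)\leq\log\sqrt n+\sqrt n\,\mathbb E\log_+\frac{\mathbb P}{\mathbb Q}\leq\log\sqrt n+\sqrt n\,\big(\KL(\mathbb P\,\|\,\mathbb Q)+1\big).
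$$
So both terms in~\eqref{e:KL} are still $o(L)$. Also $\sqrt n\,h^{1/n}\to0$. Therefore
\begin{equation}\label{e:indep}
I(X;Y),\ I(X;Z),\ \KL(\mathbb P_X\,\|\,\mu')=o(L),\qquad \hh(Z)\leq D.
\end{equation}

\noindent\emph{The profile.} Define linear maps $\T_x:\R^d\to\R^d$ by
$$
(\T_xz)_j:=\sum_{i=1}^j\binom ji(-x)^{j-i}z_i.
$$
The binomial theorem gives $\T_x(\gamma(x')-\gamma(x''))=\gamma(x'-x)-\gamma(x''-x)$. Hence $\T_x\T_{x'}=\T_{x+x'}$. For rational $a\in[0,1]$ and $\alpha\in[0,1]^d$, put
$$
g(a):=\hh([X]_a),\qquad \Phi(\alpha):=\hh([\T_XZ]_\alpha\mid X).
$$
Both functions are nondecreasing and 1-Lipschitz in each variable, and $g(0)=0$. The function $\Phi$ is submodular, because $[z]_{\alpha\vee\beta}$ is equivalent to the pair $([z]_\alpha,[z]_\beta)$, and each member of this pair determines $[z]_{\alpha\wedge\beta}$.

Extend $g$ and $\Phi$ by continuity, and then put $\Phi(\alpha):=\Phi((\alpha\vee0)\wedge\one)$ on $\R^d$. This is a profile, and $\Phi(\one)-\Phi(0)\leq\hh(Z)\leq D$. The lower bound in~\eqref{e:g} follows from $\KL(\mathbb P_X\|\mu')=o(L)$. The upper bound holds because $\mathbb P_X\ll\mu'$.

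It remains to verify~\eqref{e:input} and~\eqref{e:chain}. We use three facts, in which $X':=[X]_u$ for a rational $u\in[0,1]$.
\begin{enumerate}
\item[(F1)] If $\xi,\xi'$ are functions of $(X',Z)$, then $\hh(\xi\mid\xi',X')=\hh(\xi\mid\xi',X)$. Indeed, $I(\xi;X\mid\xi',X')\leq I(Z;X)=o(L)$.
\item[(F2)] If $\xi$ is a function of $(X',Z)$, or of $(X',Y)$, then $\hh([X]_{u+r}\mid X',\xi)=g(u+r)-g(u)$ for rational $r\in[0,1-u]$. This follows from~\eqref{e:indep} in the same way.
\item[(F3)] Let $\alpha\in[0,1]^d$ be rational, with $\alpha_{j+1}-\alpha_j\leq u$ for all $j$. Then $\T_{\pm(X-X')}$ maps the box $\{|z_j|\leq h^{\alpha_j}\}$ into a bounded dilate of itself. So, given $X$, the variables $[\T_XZ]_\alpha$ and $[\T_{X'}Z]_\alpha$ determine each other up to $\mathcal O(1)$ choices. By (F1), $\Phi(\alpha)=\hh([\T_{X'}Z]_\alpha\mid X')$.
\end{enumerate}

\subsubsection{The first coordinate}

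\begin{proof}[Proof of~\eqref{e:input}]
Let $t,a,\ell>0$ be rational, with $u:=t+a\leq1-\ell$. Put
$$
\alpha:=\lambda(t,a)\wedge\one,\qquad\alpha^+:=\alpha+\ell e_1,\qquad X':=[X]_u,\qquad V:=\T_{X'}Z.
$$
By the definition of $Z$,
$$
V=\T_{X'}(Y+\gamma(X'))+\gamma(X-X')+\mathcal O(h).
$$
The $j$-th coordinate of $\gamma(X-X')$ is at most $h^{ju}\leq h^{\alpha_j}$. So, given $(X',Y)$, the variable $[V]_\alpha$ takes $\mathcal O(1)$ values. Given $(X',Y)$, the first coordinate of $[V]_{\alpha^+}$ also determines $[X]_{u+\ell}$ up to $\mathcal O(1)$ choices. By (F3) and (F2),
$$
\begin{aligned}
\Phi(\alpha^+)-\Phi(\alpha)&=\hh([V]_{\alpha^+}\mid[V]_\alpha,X')\geq\hh([V]_{\alpha^+}\mid X',Y)\\
&\geq\hh([X]_{u+\ell}\mid X',Y)=g(u+\ell)-g(u).
\end{aligned}
$$
This extends to real $t,a,\ell$ by continuity. Divide by $\ell$ and let $\ell\to0$.
\end{proof}

\subsubsection{From one coordinate to the next}

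\begin{proof}[Proof of~\eqref{e:chain}]
By Lemma~\ref{l:diff}, we may assume that $\Phi$ is differentiable at $\lambda(t,a)$ and $g$ is differentiable at $a$. Suppose that $t+(k+1)a<1$, $b_k>0$, and $p:=g'(a)>0$. Put $q:=b_k+b_{k+1}$.

\smallskip\noindent 1. Let $\ell>0$ be small and rational. Choose rationals $t',a'$ within $\ell^2$ of $t,a$, and put
$$
u:=a'+\ell,\qquad \beta:=\Big(\lambda(t',a')+\ell\sum_{j>k}e_j\Big)\wedge\one.
$$
Then $\beta_{k+1}+\ell<1$, and
\begin{equation}\label{e:onegap}
\beta_{k+1}-\beta_k=u,\qquad \beta_{j+1}-\beta_j\leq u-\ell\quad\text{for }j\neq k.
\end{equation}
Put $X':=[X]_u$, $V:=\T_{X'}Z$, and $\Xi:=(X',[V]_\beta)$. Define rescaled positions in $[0,1)$ by
$$
\theta:=h^{-u}(X-X'),\qquad w_j:=h^{-\beta_j}(V_j-[V_j]_{\beta_j}),\qquad
W:=\Big(w_k,\frac{w_{k+1}}{k+1}\Big).
$$
Since $\T_XZ=\T_{X-X'}V$, we have
$$
h^{-\beta_j}\big(\T_XZ-\T_{X-X'}[V]_\beta\big)_j=\sum_{i\leq j}\binom ji(-\theta)^{j-i}h^{(j-i)u-(\beta_j-\beta_i)}w_i.
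$$
By~\eqref{e:onegap}, the right-hand side equals
\begin{equation}\label{e:proj}
\begin{cases}
w_j+\mathcal O(h^\ell),&j\neq k+1,\\
(k+1)(W_2-\theta W_1)+\mathcal O(h^\ell),&j=k+1.
\end{cases}
\end{equation}
So only one coordinate depends on $\theta$ at this resolution, and it is a planar projection of $W$.

\smallskip\noindent 2. Let $r\in[0,\ell]$ be rational and put $\omega:=[W_2-[\theta]_\ell W_1]_\ell$. By~\eqref{e:proj} and (F3), given $X$, the two variables on each of the following lines determine each other up to $\mathcal O(1)$ choices:
$$
\begin{aligned}
(\Xi,[W]_r)&\quad\text{and}\quad[\T_XZ]_{\beta+r(e_k+e_{k+1})},\\
(\Xi,\omega)&\quad\text{and}\quad[\T_XZ]_{\beta+\ell e_{k+1}}.
\end{aligned}
$$
Now use (F1) with $X'$ and with $[X]_{u+\ell}$, then (F2), and the differentiability of $\Phi$ and $g$. As $\ell\to0$ we obtain, uniformly in $r$,
\begin{equation}\label{e:three}
\begin{aligned}
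\hh([W]_r\mid\Xi)&=qr+o(\ell),\\
\hh([\theta]_r\mid\Xi,[W]_\ell)&=pr+o(\ell),\\
\hh([\theta]_\ell,\omega\mid\Xi)&=\hh([\theta]_\ell\mid\Xi)+\hh(\omega\mid\Xi,[\theta]_\ell)=(p+b_{k+1})\ell+o(\ell).
\end{aligned}
\end{equation}

\noindent 3. Fix $\kappa>0$ and take $\epsilon\leq\kappa$ as in Theorem~\ref{t:RW}. Fix an integer $M\geq20/\epsilon$. Then fix $\ell$ so small that the errors in~\eqref{e:three} are at most $\epsilon\ell/20$, and put $\delta:=h^\ell$.

Consider the conditional probabilities of the observed values in the three lines of~\eqref{e:three}, for $r\in\{0,\ell/M,\dots,\ell\}$. By the definition of rates, for large $n$ there is an event $\mathcal E$ of probability at least $\frac12$ on which they equal
$$
h^{qr},\qquad h^{pr},\qquad\delta^{p+b_{k+1}},
$$
respectively, up to factors between $\delta^{\epsilon/10}$ and $\delta^{-\epsilon/10}$. Condition on a value of $\Xi$ for which $\mathcal E$ still has probability at least $\frac12$.

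Let $\mathcal P$ consist of the dyadic $\delta$-squares $P$ with $\mathbb P(\mathcal E\mid W\in P)\geq\frac14$. Their total probability is at least $\frac14$, so $\#\mathcal P\geq\frac14\delta^{-q+\epsilon/10}$. For $r$ as above, a dyadic square of side $h^r$ contains at most $h^{qr}\delta^{-q-\epsilon/5}$ of them. Passing to intermediate scales costs a factor $C\delta^{-2/M}$. So $\mathcal P$ is a $(\delta,q,\delta^{-\epsilon})$-set. For each $P\in\mathcal P$, the same count shows that the values of $[\theta]_\ell$ that occur on $\mathcal E\cap\{W\in P\}$ give a $(\delta,p,\delta^{-\epsilon})$-set of slopes.

Let $\mathcal T$ consist of the dyadic $\delta$-tubes whose parameter square has a corner $([\theta]_\ell,\omega)$, at its lower left, that occurs on $\mathcal E$. By the definition of $\omega$, each such tube contains the corresponding point $W$. So Theorem~\ref{t:RW} applies. On the other hand, $\#\mathcal T\leq\delta^{-p-b_{k+1}-\epsilon}$. Comparing the two bounds and letting $\kappa\to0$, we get
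$$
b_{k+1}\geq\min\Big(b_k+b_{k+1},\ \frac{p+b_k+b_{k+1}}2,\ 1\Big).
$$
Since $b_k>0$, this says that $b_{k+1}\geq\min(1,b_k+p)$.
\end{proof}

This completes the proof of Proposition~\ref{p:limit}.

\subsubsection{End of the proofs}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
Let $d_0$ be given by Proposition~\ref{p:fill} for $(s,\tau,\eta/2)$. Suppose that the theorem fails for some $d\geq d_0$. Then for each $n$ there is a counterexample $\mu_n$ with $\epsilon=1/n$, $K=2K_n$, and $\log(1/h)\geq n\cdot n!$. Round $\log(1/h)$ down to a multiple $L_n$ of $n!$. This replaces $h$ by a larger number $h_n=h^{1+o(1)}$.

Proposition~\ref{p:limit} applies with $D=(1-\eta)d$. By~\eqref{e:frost} and~\eqref{e:g}, we have $g(a)\geq sa$ on $[0,\tau]$. Proposition~\ref{p:fill} now gives $\Phi(\one)-\Phi(0)\geq(1-\eta/2)d>D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
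Argue in the same way, with $D=D_d(s)-\eta$. This time~\eqref{e:g} gives $g(a)=sa$ on $[0,1]$. By~\eqref{e:input} and~\eqref{e:chain}, we have $b_j(t,a)\geq\min(js,1)$ for almost every $t,a>0$ with $t+da<1$. So for almost every small $a>0$,
$$
\Phi(\one)-\Phi(0)\geq\int_0^{1-da}\sum_jb_j(t,a)\,dt\geq(1-da)D_d(s).
$$
Letting $a\to0$ contradicts $\Phi(\one)-\Phi(0)\leq D$.
\end{proof}

\end{document}
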